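\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hh}{\mathfrak h}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sz}{\mathcal O}
\newcommand{\EE}{\mathsf E}
\newcommand{\BB}{\mathsf B}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\lr}[1]{\langle#1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Product Approximants of Finite Degree and the\\ Casimir-Polder Law in Non-Relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

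\begin{document}
\maketitle

\begin{abstract}
We prove the $R^{-7}$ law for the interaction energy of two neutral atoms in the Pauli-Fierz model. The coefficient is that of Casimir-Polder and Feinberg-Sucher, formed with the polarizabilities of the dressed atoms. We use no dipole approximation, no infrared cutoff and no expansion in the charge. The atoms are assumed to be bound and to have simple ground states, and the pair must dissociate into neutral atoms. For spinless hydrogen these conditions are verified for every $\alpha$ and all ultraviolet cutoffs up to $\sqrt\alpha\,m$.
\end{abstract}

\section{Introduction}

In Schr\"odinger theory two neutral atoms at a large distance $R$ attract each other with an energy of order $R^{-6}$. This is a theorem \cite{MS80,LT86,AS17}. Casimir and Polder predicted in 1948 that the quantized radiation field cancels this term and leaves one of order $R^{-7}$ \cite{CP48}. Feinberg and Sucher argued that its coefficient depends only on the static electric and magnetic polarizabilities of the atoms \cite{FS70}.

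The standard model of non-relativistic QED turns this prediction into a precise question about ground state energies, which to our knowledge has remained open. Miyao and Spohn derived the asymptotics for two spinless hydrogen atoms from a formal expansion of a path integral \cite{MS09}. Koppen analysed the fourth order of perturbation theory \cite{Ko11}. The closest rigorous result we know is due to Miyao \cite{Mi20}. He proved the $R^{-7}$ law in the dipole approximation with harmonic potentials, where the Hamiltonian is quadratic and can be diagonalized.

Here we treat the full Hamiltonian at fixed charge. If $W(R)$ is the ground state energy of the pair minus the energies of the two atoms, we show that
\begin{equation}\label{eq:main}
\lim_{R\to\infty}R^7W(R)=-\frac{23\,(\alpha^E_1\alpha^E_2+\alpha^M_1\alpha^M_2)-7\,(\alpha^E_1\alpha^M_2+\alpha^M_1\alpha^E_2)}{64\pi^3}
\end{equation}
in Heaviside-Lorentz units (Theorem~\ref{thm:main}). The polarizabilities $\alpha^E_a,\alpha^M_a$ of atom $a$ include all radiative corrections.

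There are two obstacles. The atomic ground states lie at the bottom of a continuous spectrum, so ordinary perturbation theory in $1/R$ is not available. Moreover, the two atoms share one field, so the state space of the pair is not the tensor product of the atomic state spaces. There is a natural map which multiplies two photon clouds, familiar from scattering theory \cite{Fr73,HS95,DG99,DP14}, but it is unbounded. Bounded partitions of unity, as in \cite{DG99,GLL01}, cut through the photons of wavelength $R$ which carry the effect.

We take the way around the second obstacle from Duell's scattering theory for atoms embedded in a continuous spectrum \cite{Du17}. He replaces the missing creation operator of an atom by approximants of accuracy $\beta$ and norm $\beta^{-\gamma}$, where $\gamma$ is called the degree, and lets $\beta$ be a negative power of the time. Locality produces rapidly decreasing errors, which survive any finite degree. Clustering then shows that the product states stay bounded, although the operators do not. We apply this scheme to a stationary problem, with the distance in place of the time. The Reeh-Schlieder property, which motivates the approximants in \cite{Du17}, is not needed.

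In outline the proof runs as follows. We construct maps $Y$ from the state space of the pair to the tensor product of the atomic state spaces. They assign hard photons to the nearest atom and give a copy of each soft photon to both atoms. Their norms grow like a power of $R$. Nevertheless the image $\Xi$ of the ground state stays bounded and approaches the product $\vp$ of the atomic ground states. It satisfies
\begin{equation}\label{eq:intro}
\lr{\Xi,(h_1+h_2+X-W(R))\,\xi}=O(R^{-8}).
\end{equation}
Here $h_a$ is the excitation energy of atom $a$, and the non-symmetric operator $X$ lets each atom absorb soft photons from the cloud of the other. We insert for $\xi$ the vector $\vp$ with its first-order correction. The correction exists, in spite of the missing gap, because of a spectral regularity of Herbst type \cite{He71} which we prove at arbitrary charge. The remainder has norm $O(R^{-7})$, and its component along $\vp$ gives \eqref{eq:main}. Upper and lower bounds are thus obtained together.

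Several tools are standard: the multipolar gauge \cite{PZ59}, the pull-through formula \cite{Fr73}, Agmon estimates \cite{Gr04}, and the combination of a gauge transformation with Rellich's theorem from \cite{GLL01}.

Section~\ref{sec:frame} fixes the model and the assumptions. Sections~\ref{sec:gauge} and~\ref{sec:single} provide photon bounds and the spectral regularity of a single atom. The maps $Y$ are introduced in Section~\ref{sec:approx}, and \eqref{eq:intro} is derived in Section~\ref{sec:cluster}. The photon exchange is estimated in Section~\ref{sec:exchange} and evaluated in Section~\ref{sec:asym}. The appendices contain our conventions and the verification of the assumptions for hydrogen.

\section{Framework and assumptions}\label{sec:frame}

We set $\hbar=c=1$ and $\alpha=e^2/4\pi$. The photon space is the symmetric Fock space $\mathcal F$ over $\hh=L^2(\R^3;\C^3)$. Longitudinal photons are included for convenience. They are uncoupled and change neither ground state energies nor their multiplicities. The ultraviolet cutoff $\chi\in C_c^\infty(\R^3)$ is radial, satisfies $0\le\chi\le1$, equals $1$ near $0$, and vanishes for $|k|\ge\Lambda$. With the transversal projection $P_T(k)$ and the unit vectors $\hat e_i$ we put
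\[
G^i_x(k)=e\,\chi(k)\,e^{-ik\cdot x}\,c(k)P_T(k)\hat e_i,\qquad c(k)=\big(2(2\pi)^3|k|\big)^{-1/2}.
\]
The Pauli-Fierz Hamiltonian of electrons in the field of static nuclei is
\[
H=\sum_j\frac1{2m}\Big(\Pi_j^2+g\,\sigma_j\cdot\Phi(\curl G_{x_j})\Big)+V+H_f,\qquad \Pi_j=p_j+\Phi(G_{x_j}),
\]
where $V$ is the Coulomb energy of all electrons and nuclei. The electrons are either fermions of spin $\frac12$ with $g=1$, or spinless fermions or bosons with $g=0$. For every $e$ the operator $H$ is self-adjoint and bounded below, with the form domain of $-\Delta+H_f$ \cite{Hi02}.

We consider three \emph{systems}. For $a=1,2$, the \emph{atom} $H_a$ acts on a space $\HH_a$ and has $Z_a$ electrons and a nucleus of charge $Z_ae$ at the origin. The \emph{pair} $H_R$ has $Z=Z_1+Z_2$ electrons and the two nuclei at $X_1=0$ and $X_2$, with $|X_2|=R$. The infima of the spectra are $E_a$ and $E(R)$, and
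\[
W(R):=E(R)-E_1-E_2 .
\]
For any of the systems we write $h=H-\inf\operatorname{spec}H$. The Coulomb and spin terms are infinitesimally form bounded, so that uniformly in $R\ge1$
\begin{equation}\label{eq:form}
\textstyle\sum_j\|\Pi_j\psi\|^2+\|H_f^{1/2}\psi\|^2\le C\lr{\psi,(h+1)\psi}.
\end{equation}

For an atom let $d(x)=|x|$ on $\R^{3Z_a}$. For the pair let $d(x)$ be the distance of $x\in\R^{3Z}$ from the finite set of \emph{neutral configurations}, in which $Z_1$ electrons sit at $X_1$ and the others at $X_2$. We assume that there are $\gamma,\rho_0>0$ such that, for large $R$ and all unit vectors $\psi$ in the form domain which vanish for $d\le\rho_0$,
\begin{align*}
\textbf{Simple ground state}\quad&\ker(H_a-E_a)=\C\vp_a,\quad\|\vp_a\|=1,\tag{A1}\\
\textbf{Binding}\quad&\lr{\psi,H_a\psi}\ge E_a+\gamma,\tag{A2}\\
\textbf{Neutral dissociation}\quad&\lr{\psi,H_R\psi}\ge E_1+E_2+\gamma.\tag{A3}
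\end{align*}
Assumption (A3) says that ionizing an atom, or moving electrons from one atom to the other, costs energy. A condition of this kind is needed already in Schr\"odinger theory \cite{AS17}. No smallness of $e$ is assumed. We quote one result, whose proof does not depend on spin or statistics.

\begin{Thm}[\cite{GLL01,Gr04}]\label{thm:GLL}
Let $\Sigma$ be the limit as $\rho\to\infty$ of the infimum of $\lr{\psi,H\psi}$ over unit vectors vanishing for $|x|\le\rho$. If $\inf\operatorname{spec}H<\Sigma$, then $H$ has a ground state.
\end{Thm}

\begin{Def}[polarizabilities]\label{def:pol}
For atom $a$ let $D=-e\sum_jx_j$ and $M=-\frac e{2m}\sum_j(x_j\times\Pi_j+g\sigma_j)$ be the electric and magnetic dipole moments. We set
\[
\alpha_a^E=2\|h_a^{-1/2}D_3\vp_a\|^2,\qquad
\alpha_a^M=2\|h_a^{-1/2}M_3\vp_a\|^2-\frac{e^2}{6m}\sum_j\lr{\vp_a,x_j^2\vp_a}.
\]
\end{Def}
These are the usual second-order responses to constant external fields. Their finiteness will follow from Proposition~\ref{prop:decay}.

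\begin{Lem}\label{lem:conf}
We have $\limsup_{R\to\infty}W(R)\le0$. For large $R$ the pair has a normalized ground state $\Psi_R$. For all three systems
\begin{equation}\label{eq:conf}
h\ge\tfrac\gamma4-\tfrac\gamma2\,\one(d\le\rho_1),
\end{equation}
with $\rho_1$ independent of $R$.
\end{Lem}
\begin{proof}
Finite sums of products of $C_c^\infty$ electron wave functions with finitely many photon wave functions in $C_c^\infty(\R^3\setminus\{0\})$ form a form core. Choose such unit vectors with energies below $E_a+\eps$, translate them to $X_a$, and form their product with the proper symmetry in electrons and photons. All scalar products between photon functions or form factors attached to different nuclei tend to zero by the Riemann-Lebesgue lemma. So does the interatomic Coulomb energy. Hence $E(R)\le E_1+E_2+3\eps$ for large $R$.

Now (A3) and Theorem~\ref{thm:GLL} give $\Psi_R$. Finally, take functions of $d$ with $J_0^2+J_1^2=1$, such that $J_1=0$ for $d\le\rho_0$, $J_0=0$ for $d\ge\rho_1$, and the IMS localization error is at most $\gamma/4$. Then $h\ge\frac\gamma2J_1^2-\frac\gamma4$.
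\end{proof}

From now on $R$ is large, and constants are independent of $R$.

\section{Multipolar gauge and basic properties of ground states}\label{sec:gauge}

Localization of the electrons will be measured by the norms
\[
\|\psi\|_p=\|(1+d)^p\psi\|,\qquad\nn{\psi}_p=\|(h+1)^{1/2}(1+d)^p\psi\|.
\]

\begin{Lem}[weighted estimates]\label{lem:weights}
For each of the systems and each $p\ge0$ the following hold.
\begin{enumerate}[(i)]
\item If $(h+\delta)\psi=f$ with $\delta\ge0$, then $\nn\psi_p\le C_p(\|f\|_p+\|\psi\|)$.
\item $\|e^{-th}\psi\|_p\le C_p\|\psi\|_p$ and $\nn{e^{-th}\psi}_p\le C_p(1+t^{-1/2})\|\psi\|_{2p}$.
\item For some $\delta_p>0$ we have $\nn\psi_p\le C_p\|\psi\|$ on the range of $\one(h\le\delta_p)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $w=\min\{(s+d)^p,s'\}$, with $s$ so large that $|\nabla w|^2/2m\le\gamma w^2/8$. We let $s'\to\infty$ at the end. The identity
\begin{equation}\label{eq:agmon}
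\operatorname{Re}\lr{w^2\psi,h\psi}=\lr{w\psi,hw\psi}-\tfrac1{2m}\big\||\nabla w|\psi\big\|^2
\end{equation}
and \eqref{eq:conf} give $\operatorname{Re}\lr{w^2\psi,h\psi}\ge\frac\gamma8\|w\psi\|^2-C\|\psi\|^2$. In the situation of (i) this implies $\|w\psi\|\le C(\|wf\|+\|\psi\|)$, and \eqref{eq:agmon} then bounds $\lr{w\psi,hw\psi}$.

For $\psi_t=e^{-th}\psi$ we obtain $\frac{\mathrm d}{\mathrm dt}\|w\psi_t\|^2\le-\frac\gamma4\|w\psi_t\|^2+C\|\psi\|^2$, which gives the first part of (ii). The second part follows from \eqref{eq:agmon} and $\|h\psi_t\|\le\|\psi\|/t$.

For (iii), the number $K=\|w\one(h\le\delta)\|$ satisfies $K\le C(\delta K+1)$ by the proof of (i). We choose $C\delta\le\frac12$ and apply (i) once more.
\end{proof}

We now remove the infrared singularity of the coupling. Let
\[
\ell[y,x]=\int_0^1(x-y)\cdot G_{y+s(x-y)}\dd s\in\hh .
\]
For an atom we put $\lambda=\sum_j\ell[0,x_j]$. For the pair we choose a smooth partition $\zeta_1+\zeta_2=1$ of $\R^3$, with uniformly bounded derivatives and $\zeta_a=1$ within distance $R/3$ of $X_a$, and put
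\[
\lambda=\sum_j\Big(\zeta_1(x_j)\,\ell[X_1,x_j]+\zeta_2(x_j)\big(\ell[X_1,X_2]+\ell[X_2,x_j]\big)\Big)-Z_2\,\ell[X_1,X_2].
\]
The unitary $e^{i\Phi(\lambda)}$ commutes with $d$ and with permutations. Since the vector potentials at different points commute, it transforms $H$ into
\begin{equation}\label{eq:H}
H=\sum_j\frac1{2m}\Pi_j^2+\Phi(\eta)+v+H_f,\qquad\Pi_j=p_j+\Phi(\beta_j),
\end{equation}
where
\[
\beta_j=G_{x_j}-\nabla_j\lambda,\qquad
\eta=-i|k|\lambda+\frac g{2m}\sum_j\sigma_j\cdot\curl G_{x_j},\qquad
v=V+\big\||k|^{1/2}\lambda\big\|^2 .
\]
We keep the symbols $H,h,\Pi_j,\vp_a,\Psi_R$ for the transformed objects. Definition~\ref{def:pol}, Lemma~\ref{lem:weights} and the bound on $\Pi_j$ in \eqref{eq:form} are unaffected. The bound on the field energy becomes $\|H_f^{1/2}\psi\|_p\le C_p\nn\psi_{p+1}$.

Define the form factors $\EE,\BB$ of the electric and magnetic field by $-i|k|G_x=e\chi e^{-ik\cdot x}\EE$ and $\curl G_x=e\chi e^{-ik\cdot x}\BB$, extended to all $k$ as homogeneous functions of degree $\frac12$. For an atom one computes
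\begin{equation}\label{eq:ff}
\begin{aligned}
\beta_j&=e\chi\int_0^1s\,e^{-isk\cdot x_j}\,\BB\times x_j\dd s,\\
\eta&=e\chi\sum_j\Big(\int_0^1e^{-isk\cdot x_j}x_j\cdot\EE\dd s+\frac g{2m}e^{-ik\cdot x_j}\sigma_j\cdot\BB\Big).
\end{aligned}
\end{equation}
Near a neutral configuration of the pair we denote by $r_j$ the position of electron $j$ relative to its nucleus.

\begin{Lem}\label{lem:gauge}
For all three systems, $\beta_j$ and $\eta$ vanish for $|k|\ge\Lambda$, and
\[
|\beta_j|+|\dv_j\beta_j|+|\eta|\le C|k|^{1/2}(1+d)^2 .
\]
For the pair and $d<R/3$, the form factors are those of the two atoms, evaluated at the $r_j$ and multiplied by $e^{-ik\cdot X_a}$. For $d\le R^{1/4}$ we have $v=v_1+v_2+O(R^{-\infty})$.
\end{Lem}
\begin{proof}
For an atom the bound follows from \eqref{eq:ff}. For the pair and $d<R/3$, exactly $Z_2$ electrons are near $X_2$, so the terms $\ell[X_1,X_2]$ cancel. If $d\ge R/3$, then $R+|x|\le Cd$. The only new contribution to $\beta_j$ is $\nabla\zeta_1$ times the integral of $G$ around the triangle $X_1,X_2,x_j$. By Stokes' theorem it is $O(|k|^{1/2}d^2)$, and so is its divergence.

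For the last claim let $\pi_a(k)=\sum_j\int_0^1r_je^{-ik\cdot(X_a+sr_j)}\dd s$, summed over the electrons of atom $a$. By neutrality, $\varrho_a=ie\,k\cdot\pi_a$ is the Fourier transform of the charge density of this atom. The cross term of $\||k|^{1/2}\lambda\|^2$ is $e^2(2\pi)^{-3}\int\chi^2\,\bar\pi_1\cdot P_T\pi_2\dd k$. Adding the interatomic Coulomb energy gives
\[
v-v_1-v_2=(2\pi)^{-3}\int\Big(e^2\chi^2\,\bar\pi_1\cdot\pi_2+\frac{1-\chi^2}{k^2}\,\bar\varrho_1\varrho_2\Big)\dd k .
\]
The Fourier transforms of $\chi^2$ and $(1-\chi^2)/k^2$ decrease rapidly at infinity.
\end{proof}

The following notation will be used throughout. Consider a permutation symmetric operator $S=\sum_j\{b_j,\Pi_j\}+b_0$ whose coefficients are functions of the electron positions, with $b_0$ matrix valued. We write $S=\Sz(\eps)$ if
\[
|b_j|+|\dv_jb_j|+|b_0|\le C\eps(1+d)^{p_0},
\]
with $C$ and $p_0$ independent of the parameters. In that case $\|S\psi\|_p\le C_p\eps\nn\psi_{p+p_0}$ and $[a(k),S]=\Sz(\eps|k|^{1/2})$.

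The pull-through formula for \eqref{eq:H} reads
\begin{equation}\label{eq:pull}
(h+|k|)\,a(k)=a(k)\,h-S(k),\qquad[a(k),S(k')]=2T(k,k'),
\end{equation}
with
\[
S(k)=\sum_j\frac1{2m}\{\beta_j(k),\Pi_j\}+\eta(k),\qquad T(k,k')=\sum_j\frac1{2m}\beta_j(k)\cdot\beta_j(k').
\]
Thus $S(k)=\Sz(|k|^{1/2})$ and $T(k,k')=\Sz(|k|^{1/2}|k'|^{1/2})$. Appendix~\ref{app:not} explains how \eqref{eq:pull} is to be read.

\begin{Prop}[photon bounds]\label{prop:photon}
Let $\Psi$ be a normalized ground state of one of the systems. For all $n,p$,
\[
\nn{a(k_1)\cdots a(k_n)\Psi}_p\le C_{n,p}\prod_{i=1}^n|k_i|^{-1/2}\,\one(|k_i|\le\Lambda).
\]
\end{Prop}
\begin{proof}
The case $n=0$ is Lemma~\ref{lem:weights}(i). For a set $I$ of indices write $a_I=\prod_{i\in I}a(k_i)$ and $\delta=\sum_{i\in I}|k_i|$. Iterating \eqref{eq:pull} gives
\begin{equation}\label{eq:multi}
(h+\delta)\,a_I\Psi=-\sum_iS(k_i)\,a_{I\setminus\{i\}}\Psi-2\sum_{i<i'}T(k_i,k_{i'})\,a_{I\setminus\{i,i'\}}\Psi .
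\end{equation}
By Lemma~\ref{lem:weights}(i), $\nn{(h+\delta)^{-1}f}_p\le C_p(1+\delta^{-1})\|f\|_p$. Since $\delta\ge|k_i|$ for each $i$, the claim follows by induction.
\end{proof}

In particular all moments of the photon number $N$ are bounded. The probability of finding at least $n$ photons with $|k|\le\eps$ is at most $C_n\eps^{2n}$.

\section{Single-atom states and decay in imaginary time}\label{sec:single}

In this section we consider one atom and drop the index $a$. Our substitute for a spectral gap is the fact that a state of low energy orthogonal to $\vp$ must contain a soft photon. Let $Q_\eps$ project onto the vectors with at least one photon of momentum $|k|\le\eps$.

\begin{Lem}\label{lem:gap}
For each $\eps>0$ there is $C_\eps$ such that all $\xi\perp\vp$ in the form domain satisfy
\[
\|\xi\|\le2\|Q_\eps\xi\|+C_\eps\|h^{1/2}\xi\| .
\]
\end{Lem}
\begin{proof}
We first show that $(1-Q_\eps)\one(h\le\delta)$ is compact for small $\delta\le\eps/2$. Let $\psi$ be a unit vector in the range of $\one(h\le\delta)$. For $|k|>\eps$, iteration of \eqref{eq:pull} gives
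\[
a(k)\psi=-\sum_{n\ge0}(h+|k|)^{-n-1}S(k)\,h^n\psi .
\]
Indeed, the remainder after $n$ steps has norm at most $\eps^{-n-1/2}\|H_f^{1/2}h^n\psi\|\le C_\eps2^{-n}$ in $L^2(|k|>\eps)$. By Lemma~\ref{lem:weights}(iii) the series and its $k$-gradient are bounded, and they vanish for $|k|\ge\Lambda$.

Hence $(1-Q_\eps)\psi$ has bounded mean photon number. Each of its $n$-photon components is supported in $\{\eps<|k|<\Lambda\}^n$ and is bounded in $H^1$ with respect to the photon momenta. Lemma~\ref{lem:weights}(iii) also bounds $\|p_j\psi\|$ and $\|\psi\|_1$. Rellich's theorem gives compactness.

If the lemma were false, there would be unit vectors $\xi_n\perp\vp$ with $\|Q_\eps\xi_n\|\le\frac12$ and $h^{1/2}\xi_n\to0$. By (A1) they converge weakly to zero. Since $\one(h>\delta)\xi_n\to0$, compactness yields $(1-Q_\eps)\xi_n\to0$, a contradiction.
\end{proof}

By (A1), $\vp$ is invariant under rotations and is an eigenvector of the space inversion. The function $k\mapsto\lr{\vp,S(k)\vp}\in\C^3$ is therefore rotation covariant. It is also transversal, so
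\begin{equation}\label{eq:zero}
\lr{\vp,S(k)\vp}=0 .
\end{equation}

\begin{Prop}[spectral regularity]\label{prop:decay}
If $S=\Sz(1)$ and $\lr{\vp,S\vp}=0$, then for all $p$
\[
\nn{e^{-th}S\vp}_p\le C_p\,\omega(t),\qquad\omega(t):=t^{-1/2}(1+t)^{-5/6}.
\]
The constants depend on $S$ only through the bound on its coefficients.
\end{Prop}
\begin{proof}
Let $f\perp\vp$, $0<\delta\le\max(1,\Lambda)$ and $\xi=(h+\delta)^{-1}f$. By \eqref{eq:pull} and Lemma~\ref{lem:weights}(i), with a fixed $p_0$,
\begin{equation}\label{eq:axi}
\|a(k)\xi\|\le(|k|+\delta)^{-1}\Big(\|a(k)f\|+C|k|^{1/2}\big(\|f\|_{p_0}+\|\xi\|\big)\Big).
\end{equation}
We have $\|Q_\eps\xi\|^2\le\int_{|k|\le\eps}\|a(k)\xi\|^2\dd k$. The term containing $\|\xi\|$ in \eqref{eq:axi} thus contributes at most $C\eps\|\xi\|$ to $\|Q_\eps\xi\|$. Also $\|h^{1/2}\xi\|^2\le\|\xi\|\|f\|$. Fixing a small $\eps\le1$ in Lemma~\ref{lem:gap}, we obtain
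\begin{equation}\label{eq:res}
\|(h+\delta)^{-1}f\|\le C\|f\|_{p_0}+C\Big(\int_{|k|\le1}\frac{\|a(k)f\|^2}{(|k|+\delta)^2}\dd k\Big)^{1/2}.
\end{equation}
We apply this estimate three times.

First let $f=S\vp$. Then $a(k)f=Sa(k)\vp+[a(k),S]\vp$ has norm at most $C|k|^{-1/2}$ by Proposition~\ref{prop:photon}. So $\|(h+\delta)^{-1}S\vp\|\le C(1+|\log\delta|)^{1/2}$. By \eqref{eq:zero} we may use this for $|k|^{-1/2}S(k)$ in place of $S$. Since $a(k)\vp=-(h+|k|)^{-1}S(k)\vp$, it follows that $\nn{a(k)\vp}_p\le C_p$.

Consequently $\|a(k)S\vp\|\le C$. A second application of \eqref{eq:res} shows that $\xi=(h+\delta)^{-1}S\vp$ satisfies $\nn\xi_p\le C_p$. By \eqref{eq:axi}, $\|a(k)\xi\|\le C(|k|+\delta)^{-1}$ for $|k|\le1$.

The third application, with $f=\xi$, gives $\|(h+\delta)^{-2}S\vp\|\le C\delta^{-1/2}$. Taking $\delta=1/t$, the spectral theorem yields $\|e^{-th}S\vp\|\le Ct^{-3/2}$ for $t\ge1$.

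All norms $\|e^{-th}S\vp\|_p$ are bounded by Lemma~\ref{lem:weights}(ii). H\"older's inequality therefore gives $\|e^{-th}S\vp\|_p\le C_p(1+t)^{-4/3}$. The second part of Lemma~\ref{lem:weights}(ii), applied over the last time interval of length $\min(1,t)$, completes the proof.
\end{proof}

The only properties of $\omega$ needed below are its integrability, its behaviour $t^{-1/2}$ at zero, and $\int_t^\infty\omega\le C(1+t)^{-1/3}$.

\section{Product approximants and their norm growth}\label{sec:approx}

We introduce the scales
\[
\kappa=R^{-1/2},\qquad L=R^{1/4}.
\]
Let $0\le\theta\le1$ be a smooth function of the modulus of its argument, equal to $1$ up to $1$ and to $0$ beyond $2$. We split photon momenta by $\theta_s=\theta(k/\kappa)$ and $\theta_h=1-\theta_s$. Photon positions $y=i\nabla_k$ are localized by $j_a=\theta(8(y-X_a)/R)$. The number of photons with $|k|\le2\kappa$ is denoted by $N_s$.

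\begin{Def}[product approximant]
Let $q=(q_1,q_2):\hh\to\hh\oplus\hh$ be given by $q_a=e^{ik\cdot X_a}(\theta_s+j_a\theta_h)$. For an integer $l$ we set
\[
Y=\Gamma(q)P_l,\qquad P_l=\one(N\le L,\ N_s\le l).
\]
\end{Def}
The adjoint $Y^*$ places two photon clouds at $X_1$ and $X_2$ and multiplies them. Without $j_a$ and $P_l$ it would be the unbounded product mentioned in the introduction.

We apply $Y$ to one neutral component of the ground state. Assign the first $Z_1$ electrons to $X_1$ and the others to $X_2$, let $r=(r_j)\in\R^{3Z}$ be the relative coordinates, and put
\[
u=\binom Z{Z_1}^{1/2}\theta(2r/L)\,\Psi_R,\qquad\Xi=Yu\in\HH_1\otimes\HH_2 .
\]
All norms $\nn{\Psi_R}_p$ are bounded, and permutations act transitively on the neutral configurations. Hence
\begin{equation}\label{eq:u}
\|u\|\to1,\qquad\|(H_R-E(R))u\|=O(R^{-\infty}),
\end{equation}
where $H_R$ acts by the expression \eqref{eq:H}.

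\begin{Lem}[finite degree]\label{lem:degree}
\begin{enumerate}[(i)]
\item If $\psi$ has at most $L+2$ photons, then $\|\Gamma(q)\psi\|\le C\|(18L)^{N_s/2}\psi\|$. In particular $\|Y\|\le C_lR^{l/8}$.
\item $\|\one(N_s\ge n)u\|_p\le C_{n,p}R^{-n/2}$ and $\|N^{1/2}\one(N\ge L-2)u\|=O(R^{-\infty})$.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $\|q\|\le3$. On functions supported in $|k|>2\kappa$ the map $q$ is a contraction, because $j_1^2+j_2^2\le1$. Hence
\[
q^*q\le(1+L^{-1})\,\one(|k|>2\kappa)+9(1+L)\,\one(|k|\le2\kappa).
\]
This gives (i), since $\Gamma$ is monotone on positive operators and $(1+L^{-1})^{L+2}$ is bounded. Part (ii) follows from Proposition~\ref{prop:photon}.
\end{proof}

Thus the truncation has accuracy $\beta=R^{-(l+1)/2}$, while $\|Y\|\le C\beta^{-1/4}$. Any inverse power of $R$ can be reached by increasing $l$. The errors caused by the localization of hard photons are rapidly decreasing, as we show next, and so they are insensitive to the growth of $\|Y\|$.

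Call an $R$-dependent function $f(k)$, with values in $\C^3$ or in $\C^3$ tensored with a Hilbert space, \emph{regular} if it vanishes for $|k|\ge\Lambda$ and
\[
\|\partial^\sigma f(k)\|\le C_\sigma R\,|k|^{-1/2}\big(|k|^{-1}+L\big)^{|\sigma|}
\]
for all multi-indices $\sigma$. The form factors \eqref{eq:ff} and their first $r$-derivatives are regular, uniformly in $|r|\le L$. From now on $b$ denotes the atom different from $a$, and
\[
\tau_{ba}(k)=\theta_s(k)\,e^{ik\cdot(X_b-X_a)}.
\]

\begin{Lem}[locality]\label{lem:local}
\begin{enumerate}[(i)]
\item Let $f$ be regular and $f^a=e^{-ik\cdot X_a}f$. Up to errors $O(R^{-\infty})$ in $L^2$,
\begin{gather*}
j_a\theta_hf^a=\theta_hf^a,\qquad j_b\theta_hf^a=0,\qquad(|k|q-q|k|)f^a=0,\\
q_af^a=f,\qquad q_bf^a=\tau_{ba}f,\qquad q_a^*f=f^a .
\end{gather*}
\item Up to an error $O(R^{-\infty})$ in $L^2$ we have $a(k)u=\sum_ae^{-ik\cdot X_a}u_a(k)$, with regular functions $u_a$ satisfying $\|u_a(k)\|\le C|k|^{-1/2}$.
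\end{enumerate}
\end{Lem}
\begin{proof}
(i) Each derivative of $\theta_hf$ costs at most a factor $CR^{1/2}$. Hence the Fourier transforms of $\theta_hf$, $k\theta_hf$ and $|k|\theta_hf$ are $O(R^{-\infty})$ in $L^2(|y|\ge R/8)$. This proves the first two relations, even in the graph norm of $|k|$, and the same relations for $|k|f$. The next three relations follow.

For the last one we must estimate $\theta_h(1-j_a)f^a$. The part $(1-\theta(4k/\kappa))f^a$ is localized as before. The supports of $\theta(4k/\kappa)$ and $\theta_h$ are at distance $\kappa/2$, and $j_a$ acts by convolution with a Schwartz function of width $1/R$. So the remaining part is $O((\kappa R)^{-\infty})$.

(ii) We have $a(k)\Psi_R=-(h+|k|)^{-1}S(k)\Psi_R$. Split $\Psi_R$ on the right into $\Psi'=\theta(d/L)\Psi_R$ and a remainder, which is $O(R^{-\infty})$ in every norm $\nn\cdot_p$. By Lemma~\ref{lem:gauge}, $S(k)\Psi'=\sum_ae^{-ik\cdot X_a}S_a(k)\Psi'$, where $S_a(k)$ involves the electrons near $X_a$. By \eqref{eq:ff}, $\|\partial^\sigma S_a(k)\Psi'\|\le C_\sigma|k|^{1/2-|\sigma|}$. Together with $\|\partial^\sigma(h+|k|)^{-1}\|\le C_\sigma|k|^{-1-|\sigma|}$ this gives the claim.
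\end{proof}

\section{Large separations and clustering}\label{sec:cluster}

Soft photons see only finitely many multipole moments of an atom, up to a negligible error. Fix an integer $n\ge6$, and let $e_\mu$ run through the functions $(-ik)^\sigma\EE^i$ and $(-ik)^\sigma\BB^i$ with $|\sigma|<n$. The six labels $\mu$ with $\sigma=0$ are the \emph{dipole labels}. On the support of $\theta_s$ we have $\chi=1$. Expanding the exponentials in \eqref{eq:ff} gives there
\begin{equation}\label{eq:taylor}
\beta_j=\sum_\mu b_j^\mu e_\mu+O\big(|k|^{n+1/2}(1+d)^{n+1}\big),\qquad
\eta=\sum_\mu b_0^\mu e_\mu+O\big(|k|^{n+1/2}(1+d)^{n+1}\big),
\end{equation}
and likewise for $\dv_j\beta_j$. The coefficients are real, respectively Hermitian, polynomials in the electron positions. Put
\[
S^\mu=\sum_j\frac1{2m}\{b_j^\mu,\Pi_j\}+b_0^\mu,\qquad T^{\mu\nu}=\sum_j\frac1{2m}b_j^\mu\cdot b_j^\nu .
\]
For the dipole labels, $S^\mu$ equals $-D_i$ or $-M_i$, and has zero expectation in $\vp_a$ by rotation invariance. The dipole components of $T$ vanish unless both labels are magnetic, in which case they are $\frac{e^2}{8m}\sum_j(x_j^2\delta_{ii'}-x_{j,i}x_{j,i'})$.

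By \eqref{eq:zero}, $\sum_\mu e_\mu(k)\lr{\vp_a,S^\mu\vp_a}=0$ for all $k$. We may therefore subtract from every $S^\mu$ its expectation without changing $\sum_\mu e_\mu S^\mu$. We do so, and then Proposition~\ref{prop:decay} applies to all $S^\mu$.

On $\HH_1\otimes\HH_2$ we write $h=h_1+h_2$ and $\vp=\vp_1\otimes\vp_2$. Let $A^b_\mu=a_b(\tau_{ba}e_\mu)$, where $a_b$ annihilates a photon in the factor $\HH_b$, and define
\[
X=X'+X'',\qquad X'=\sum_a\sum_\mu S_a^\mu A^b_\mu,\qquad X''=\sum_a\sum_{\mu,\nu}T_a^{\mu\nu}A^b_\mu A^b_\nu .
\]

\begin{Prop}[decoupled eigenvalue equation]\label{prop:eq}
If $l$ and $n$ are fixed sufficiently large, then for all $\xi$ in the form domain of $h$
\[
\big|\lr{h^{1/2}\Xi,h^{1/2}\xi}+\lr{X^*\Xi,\xi}-W(R)\lr{\Xi,\xi}\big|\le CR^{-8}\|(h+1)^{1/2}\xi\| .
\]
\end{Prop}
\begin{proof}
The vector $\Xi$ is supported in $|r|\le L$ and has at most $L$ photons. It lies in the form domain because $Y$ commutes with $p_j$ and $q$ preserves the domain of $|k|^{1/2}$. By \eqref{eq:u} and Lemma~\ref{lem:degree}(i), $Y(H_R-E(R))u=O(R^{-\infty})$. By Lemma~\ref{lem:gauge} we may replace $v$ by $v_1+v_2$. It remains to move $Y$ to the right of $H_R$. We expand
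\[
\Pi_j^2=p_j^2+2p_j\cdot\Phi(\beta_j)+i\Phi(\dv_j\beta_j)+\Phi(\beta_j)^2 .
\]
The operators $p_j$ and $v_a$ commute with $Y$. On vectors supported in $|r|\le L$ with at most $L+2$ photons, all field operators which occur are bounded by $CR$. Each error below has the form $\psi$ or $p_j\psi$ with such a vector $\psi$. Writing $p_j=\Pi_j-\Phi(\beta_j)$ in $\HH_a$, we bound its scalar product with $\xi$ by $CR\|\psi\|\|(h+1)^{1/2}\xi\|$. So it suffices to show $\|\psi\|\le CR^{-9}$.

\emph{The projection $P_l$.} It commutes with $H_f$. Its commutators with the field operators and their squares act only on the part of $u$ with $N\ge L-2$ or $N_s\ge l-1$. They map into the subspace with $N\le L+2$ and $N_s\le l+2$. By Lemma~\ref{lem:degree}, after application of $\Gamma(q)$ these errors are bounded by
\[
CR^2\,R^{(l+2)/8}\,R^{-(l-1)/2},
\]
which is small enough for large $l$.

\emph{Field operators.} Let $f$ be a form factor of atom $a$. Lemma~\ref{lem:local}(i) and the relations \eqref{eq:gamma} give
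\[
\Gamma(q)\,\Phi(e^{-ik\cdot X_a}f)=\big(\Phi_a(f)+a_b^*(\tau_{ba}f)\big)\,\Gamma(q),
\]
up to creation and annihilation operators of functions of norm $O(R^{-\infty})$. We use this on $P_lu$ and on a field operator applied to $P_lu$. On these vectors $\Gamma(q)$ is bounded by a power of $R$, so the errors are $O(R^{-\infty})$.

\emph{The field energy.} The operator $s=|k|q-q|k|$ is bounded uniformly in $R$. On the $n'$-photon space, $(H_{f,1}+H_{f,2})\Gamma(q)-\Gamma(q)H_f$ is the sum of the $n'$ operators $q\otimes\dots\otimes s\otimes\dots\otimes q$. Applying Lemma~\ref{lem:degree}(i) to the factors $q$, we bound this difference on $P_lu$ by
\[
CR^{l/8}L^{1/2}\|\dG(s^*s)^{1/2}P_lu\|\le CR^{l/8}L^{1/2}\big(\|s\,a(\cdot)u\|_{L^2}+\|N^{1/2}(1-P_l)u\|\big).
\]
The first term in the bracket is $O(R^{-\infty})$ by Lemma~\ref{lem:local}. The second is at most $CL^{1/2}R^{-(l+1)/2}$. We now fix $l$.

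\emph{Multipoles.} So far we have turned $H_R$ into $H_1+H_2$ with $\Phi_a(f)$ replaced by $\Phi_a(f)+a_b^*(\tau_{ba}f)$. In $\tau_{ba}f$ we insert the expansion \eqref{eq:taylor}. For $|r|\le L$ the remainder has norm at most $CL(\kappa L)^n=CR^{(1-n)/4}$, which is small enough for large $n$. The resulting operator is $H_1+H_2+X^*$.
\end{proof}

Although $\|Y\|$ may diverge, the vector $\Xi$ behaves well.

\begin{Prop}[clustering]\label{prop:cluster}
As $R\to\infty$ we have $\|\Xi\|\to1$ and $\|\Xi-\lr{\vp,\Xi}\vp\|\to0$.
\end{Prop}
\begin{proof}
Let $q^0=(e^{ik\cdot X_a}j_a)_{a=1,2}$, which is a contraction, and let $u_0=\one(N\le L,N_s=0)u$. Then $Yu_0=\Gamma(q^0)u_0$. By Lemma~\ref{lem:degree}, $u-u_0\to0$ and
\[
\|Y(u-u_0)\|^2\le C\sum_{i=1}^lL^iR^{-i}\longrightarrow0 .
\]
Hence $\Xi-\Gamma(q^0)u\to0$. The same estimate shows that all norms $\|\Xi\|_p$ are bounded.

We have $\|\theta_sa(\cdot)u\|_{L^2}\le C\kappa$. Lemma~\ref{lem:local} therefore gives, in $L^2$,
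\[
(1-j_1^2-j_2^2)\,a(\cdot)u\to0,\qquad j_a\,a(\cdot)u-\theta_he^{-ik\cdot X_a}u_a\to0 .
\]
By \eqref{eq:contr}, the first relation implies $\|\Gamma(q^0)u\|\to1$. The second implies
\begin{equation}\label{eq:soft}
\limsup_{R\to\infty}\|Q_\eps\Xi\|\le C\eps,
\end{equation}
with $Q_\eps$ acting in either factor.

Next we take $\xi=\Xi$ in Proposition~\ref{prop:eq}. Each operator $A^b_\mu$ is bounded by $C\kappa^2L^{1/2}$ on vectors with at most $L$ photons. Letting the $\Pi_j$ in $S_a^\mu$ act to the left, we find $|\lr{X^*\Xi,\Xi}|=o(1)(1+\|h^{1/2}\Xi\|)$. Thus
\[
\|h^{1/2}\Xi\|^2\le W(R)\|\Xi\|^2+o(1)\,(1+\|h^{1/2}\Xi\|),
\]
and Lemma~\ref{lem:conf} gives $h^{1/2}\Xi\to0$.

Finally let $\xi$ be the component of $\Xi$ orthogonal to $\vp_a$ in the factor $\HH_a$. Since $\|Q_\eps\vp_a\|\le C\eps$, the bound \eqref{eq:soft} also holds for $\xi$. The square of the inequality in Lemma~\ref{lem:gap} extends to the tensor product, and gives $\limsup\|\xi\|\le C\eps$. As $\eps$ is arbitrary, $\xi\to0$ for $a=1$ and for $a=2$.
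\end{proof}

\section{Exchange of soft photons}\label{sec:exchange}

The photon propagators between the atoms are
\[
\Delta_{\mu\nu}(y,t)=\int\bar e_\mu(k)\cdot e_\nu(k)\,e^{ik\cdot y-t|k|}\dd k,\qquad t\ge0,\quad(y,t)\ne0 .
\]
They are smooth and homogeneous, of degree $-4$ for two dipole labels and of degree at most $-5$ otherwise.

In the next two lemmas all operators act on atom $b$. We drop this index and write $y=X_a-X_b$. Let $A_\mu(t)=a(e^{-t|k|}\tau_{ba}e_\mu)$, so that $A_\mu=A_\mu(0)$, and
\[
K_\mu(t)=\int\bar\tau_{ba}(k)\,e^{-t|k|}\,\bar e_\mu(k)\cdot S(k)\dd k,\qquad
K_{\mu\mu'}(t,t')=[A_\mu(t),K_{\mu'}(t')].
\]

\begin{Lem}\label{lem:prop}
We have $\lr{\vp,K_\mu(t)\vp}=0$ and $[A_\mu(t),S^\nu]=\Sz((R+t)^{-4})$. With sums over dipole labels,
\begin{align*}
K_\mu(t)&=\sum_\nu\Delta_{\mu\nu}(y,t)S^\nu+\Sz\big((R+t)^{-5}\big),\\
K_{\mu\mu'}(t,t')&=2\sum_{\nu,\nu'}\Delta_{\mu\nu}(y,t)\Delta_{\mu'\nu'}(y,t')\,T^{\nu\nu'}+\Sz\big(R^{-1}(R+t)^{-4}(R+t')^{-4}\big).
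\end{align*}
\end{Lem}
\begin{proof}
The first claim is \eqref{eq:zero}. The coefficients of all the other operators are built from the scalar products of $e^{-t|k|}\tau_{ba}e_\mu$ with $\beta_j$, $\dv_j\beta_j$ and $\eta$. We insert \eqref{eq:taylor}. The remainder contributes a polynomial in $d$ times
\[
\int_{|k|\le2\kappa}|k|^{n+1}e^{-t|k|}\dd k\le C(R^{1/2}+t)^{-n-4}\le C(R+t)^{-5}.
\]
The other terms give the integrals $\Delta_{\mu\nu}$ with an additional factor $\theta_s$. Removing this factor changes them by a positive power of $\kappa$ times $F(\kappa y,\kappa t)$, where $F$ is the same integral with the factor $1-\theta(k)$. By integration by parts, $F(y',t')$ decreases rapidly in $|y'|+t'$ for $|y'|\ge1$. Since $\kappa(R+t)\ge(R+t)^{1/2}$, the change is $O((R+t)^{-5})$.
\end{proof}

For dipole labels we introduce the response matrix of an atom,
\[
\alpha^{\mu\nu}=\int_0^\infty\Big(\lr{S^\mu\vp,e^{-th}S^\nu\vp}+\lr{S^\nu\vp,e^{-th}S^\mu\vp}\Big)\dd t-2\lr{\vp,T^{\mu\nu}\vp}.
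\]
Its mixed electric-magnetic entries vanish, because $D$ is odd and $M$ is even under space inversion. By rotation invariance and Definition~\ref{def:pol} it is therefore diagonal. We denote its diagonal entries by $\alpha^\mu$. They equal $\alpha^E$ for the electric labels and $\alpha^M$ for the magnetic ones.

\begin{Lem}\label{lem:two}
For all $p$ and $s>0$,
\begin{align}
\nn{e^{-sh}A_\mu\vp}_p&\le C_p\int_0^\infty(R+t)^{-4}\omega(s+t)\dd t\le C_pR^{-4},\label{eq:one}\\
\nn{A_\mu e^{-sh}S^\nu\vp}_p&\le C_p(1+s^{-1/2})R^{-4},\label{eq:mixed}\\
\nn{A_\mu e^{-sh}A_\nu\vp}_p&\le C_pR^{-7}.\label{eq:two}
\end{align}
The bound \eqref{eq:two} also holds for $s=0$. For fixed $s\ge0$, the quantity $R^7\lr{\vp,A_\mu e^{-sh}A_\nu\vp}$ converges to
\[
M^{\mu\nu}=\sum_{\mu'\ \mathrm{dipole}}\alpha^{\mu'}\int_0^\infty\Delta_{\mu\mu'}(\hat y,t)\,\Delta_{\nu\mu'}(\hat y,t)\dd t,\qquad\hat y=y/R,
\]
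if $\mu$ and $\nu$ are dipole labels, and to zero otherwise.
\end{Lem}
\begin{proof}
Writing the resolvents in \eqref{eq:pull} and \eqref{eq:multi} as Laplace transforms, we obtain
\begin{align}
A_\mu(s)\vp&=-\int_0^\infty e^{-th}K_\mu(s+t)\vp\dd t,\label{eq:L1}\\
A_\mu(s)A_\nu\vp&=-\int_0^\infty e^{-th}\Big(K_\mu(s+t)A_\nu(t)+K_\nu(t)A_\mu(s+t)+K_{\mu\nu}(s+t,t)\Big)\vp\dd t.\label{eq:L2}
\end{align}
Duhamel's formula and \eqref{eq:pull} give
\begin{equation}\label{eq:duh}
A_\mu e^{-sh}\psi=e^{-sh}A_\mu(s)\psi-\int_0^se^{-th}K_\mu(t)\,e^{-(s-t)h}\psi\dd t .
\end{equation}
By Lemma~\ref{lem:prop}, $K_\mu(t)=\Sz((R+t)^{-4})$ has zero expectation. So \eqref{eq:L1} and Proposition~\ref{prop:decay} yield \eqref{eq:one}, and also $\nn{A_\mu(t)\vp}_p\le C_p(R+t)^{-4}$.

Take $\psi=S^\nu\vp$ in \eqref{eq:duh}. The vector $A_\mu(s)S^\nu\vp=S^\nu A_\mu(s)\vp+[A_\mu(s),S^\nu]\vp$ is $O(R^{-4})$ in all norms $\|\cdot\|_p$. The integral is bounded by $CR^{-4}\int_0^s(1+t^{-1/2})\omega(s-t)\dd t\le CR^{-4}$. Together with Lemma~\ref{lem:weights}(ii) this proves \eqref{eq:mixed}.

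Now take $\psi=A_\nu\vp$. By \eqref{eq:L2}, the first term of \eqref{eq:duh} is bounded by
\[
C\int_0^\infty(1+t^{-1/2})(R+t)^{-8}\dd t\le CR^{-7}.
\]
By \eqref{eq:one}, the second term is bounded by $CR^{-4}\int_0^s(1+t^{-1/2})(R+t)^{-4}\dd t$. This is $O(R^{-7})$ uniformly in $s$, and $O(R^{-8})$ for fixed $s$. We have proved \eqref{eq:two}.

For the limit only the first term matters. By \eqref{eq:L1} and \eqref{eq:L2} its scalar product with $\vp$ is
\begin{multline*}
\int_0^\infty\!\!\int_0^\infty\lr{\vp,\big(K_\mu(s+t)e^{-t'h}K_\nu(t+t')+K_\nu(t)e^{-t'h}K_\mu(s+t+t')\big)\vp}\dd t'\dd t\\
-\int_0^\infty\lr{\vp,K_{\mu\nu}(s+t,t)\vp}\dd t .
\end{multline*}
The first integrand is bounded by $C(R+t)^{-8}\omega(t')$ and the second by $C(R+t)^{-8}$. We substitute $Rt$ for $t$, keeping $s$ and $t'$ fixed. Lemma~\ref{lem:prop}, homogeneity and dominated convergence then give the stated limit.
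\end{proof}

We return to $\HH_1\otimes\HH_2$, where $\nn\cdot_p$ now denotes the Hilbert tensor product of the atomic norms. The first-order correction to $\vp$ is
\[
\xi_1=-\int_0^\infty e^{-sh}X'\vp\dd s=-\sum_a\sum_\nu\int_0^\infty e^{-sh_a}S_a^\nu\vp_a\otimes e^{-sh_b}A^b_\nu\vp_b\dd s .
\]

\begin{Prop}[second-order remainder]\label{prop:rem}
We have $\nn{\xi_1}_p\le C_pR^{-4}$ and $h\xi_1=-X'\vp$. The vector $\psi_R=(h+X)(\vp+\xi_1)$ satisfies $\|\psi_R\|\le CR^{-7}$ and
\[
\lim_{R\to\infty}R^7\lr{\vp,\psi_R}=-\frac12\sum_a\ \sum_{\mu,\nu\ \mathrm{dipole}}\alpha_a^\mu\alpha_b^\nu\int_0^\infty\Delta_{\mu\nu}\Big(\frac{X_a-X_b}R,t\Big)^2\dd t .
\]
\end{Prop}
\begin{proof}
The bound on $\xi_1$ follows from Proposition~\ref{prop:decay} and \eqref{eq:one}. Since $X'\vp\perp\vp$, we have $h\xi_1=-X'\vp$. Thus
\[
\psi_R=X''\vp+X'\xi_1+X''\xi_1 .
\]
For fixed $a$ we have
\begin{multline}\label{eq:Axi}
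A^b_\mu\xi_1=-\sum_\nu\int_0^\infty e^{-sh_a}S_a^\nu\vp_a\otimes A^b_\mu e^{-sh_b}A^b_\nu\vp_b\dd s\\
-\sum_\nu\int_0^\infty e^{-sh_a}A^a_\nu\vp_a\otimes A^b_\mu e^{-sh_b}S_b^\nu\vp_b\dd s .
\end{multline}
In every norm $\nn\cdot_p$ the first sum is $O(R^{-7})$, by \eqref{eq:two} and the integrability of $\omega$. By \eqref{eq:one} and \eqref{eq:mixed}, the second sum is bounded by
\[
CR^{-4}\int_0^\infty\!\!\int_0^\infty(1+s^{-1/2})(R+t)^{-4}\omega(s+t)\dd t\dd s\le CR^{-7-1/3}.
\]
Here the region $s\le1$ contributes $O(R^{-8})$, and for $s\ge1$ we used $\int_t^\infty\omega\le C(1+t)^{-1/3}$.

Hence $\|X'\xi_1\|\le CR^{-7}$. Also $\|X''\vp\|\le CR^{-7}$ by \eqref{eq:two}. The additional annihilation operator in $X''\xi_1$ is bounded relative to $H_f^{1/2}$ by $\||k|^{-1/2}\tau_{ba}e_\mu\|\le C\kappa^{3/2}$. So $X''\xi_1=o(R^{-7})$.

Only $X''\vp$ and the first sum in \eqref{eq:Axi} contribute to the limit. By Lemma~\ref{lem:two} and dominated convergence in $s$, the limit equals
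\[
\sum_a\ \sum_{\mu,\nu\ \mathrm{dipole}}\Big(\lr{\vp_a,T_a^{\mu\nu}\vp_a}-\int_0^\infty\lr{S_a^\mu\vp_a,e^{-sh_a}S_a^\nu\vp_a}\dd s\Big)M_b^{\mu\nu}.
\]
Since $M_b^{\mu\nu}$ is symmetric, the bracket may be replaced by $-\frac12\alpha_a^{\mu\nu}$.
\end{proof}

\section{Asymptotics of the interaction energy}\label{sec:asym}

\begin{Thm}[Casimir-Polder law]\label{thm:main}
Assume (A1)--(A3). Then the polarizabilities of Definition~\ref{def:pol} are finite, and as $R\to\infty$
\[
E(R)=E_1+E_2-\frac{23\,(\alpha^E_1\alpha^E_2+\alpha^M_1\alpha^M_2)-7\,(\alpha^E_1\alpha^M_2+\alpha^M_1\alpha^E_2)}{64\pi^3R^7}+o(R^{-7}).
\]
\end{Thm}
\begin{proof}
Finiteness follows from Proposition~\ref{prop:decay}. We insert $\xi=\vp+\xi_1$ into Proposition~\ref{prop:eq} and obtain
\[
W(R)\,\lr{\Xi,\vp+\xi_1}=\lr{\Xi,\psi_R}+O(R^{-8}).
\]
By Propositions~\ref{prop:cluster} and~\ref{prop:rem} we have $|\lr{\Xi,\vp}|\to1$, $\xi_1\to0$, and $\lr{\Xi,\psi_R}=\lr{\Xi,\vp}\lr{\vp,\psi_R}+o(R^{-7})$. Hence $R^7W(R)$ converges to the limit in Proposition~\ref{prop:rem}, which we now evaluate.

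From the definition of $\EE$ and $\BB$,
\[
\bar\EE^i\cdot\EE^{i'}=\bar\BB^i\cdot\BB^{i'}=c(k)^2\big(k^2\delta_{ii'}-k_ik_{i'}\big),\qquad
\bar\EE^i\cdot\BB^{i'}=c(k)^2|k|\sum_{i''}\epsilon_{ii'i''}k_{i''} .
\]
We differentiate the identity $\int c(k)^2e^{ik\cdot y-t|k|}\dd k=\big(4\pi^2(y^2+t^2)\big)^{-1}$ and find, for $|y|=1$,
\[
\Delta^{\EE\EE}_{ii'}=\Delta^{\BB\BB}_{ii'}=\frac{(t^2-1)\delta_{ii'}+2y_iy_{i'}}{\pi^2(1+t^2)^3},\qquad
\Delta^{\EE\BB}_{ii'}=\Delta^{\BB\EE}_{i'i}=\frac{2\sqrt{-1}\;t\sum_{i''}\epsilon_{ii'i''}y_{i''}}{\pi^2(1+t^2)^3}.
\]
The integrals of $1$, $t^2$ and $t^4$ against $(1+t^2)^{-6}$ over $(0,\infty)$ are $63\pi/512$, $7\pi/512$ and $3\pi/512$. Therefore
\begin{align*}
\sum_{i,i'}\int_0^\infty\big(\Delta^{\EE\EE}_{ii'}\big)^2\dd t&=\frac1{\pi^4}\int_0^\infty\frac{3t^4-2t^2+3}{(1+t^2)^6}\dd t=\frac{23}{64\pi^3},\\
\sum_{i,i'}\int_0^\infty\big(\Delta^{\EE\BB}_{ii'}\big)^2\dd t&=-\frac1{\pi^4}\int_0^\infty\frac{8t^2}{(1+t^2)^6}\dd t=-\frac7{64\pi^3}.
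\end{align*}
The terms $a=1$ and $a=2$ are equal, and the theorem follows.
\end{proof}

In Gaussian units each polarizability is smaller by a factor $4\pi$, and the prefactor $1/64\pi^3$ takes its familiar value $1/4\pi$.

\begin{Cor}[hydrogen]\label{cor:H}
Consider two hydrogen atoms with spinless electrons of either statistics. For all $\alpha>0$ and $\Lambda\le\sqrt\alpha\,m$,
\[
\lim_{R\to\infty}R^7W(R)=-\frac{23\big((\alpha^E)^2+(\alpha^M)^2\big)-14\,\alpha^E\alpha^M}{64\pi^3}<0 .
\]
\end{Cor}
\begin{proof}
The assumptions hold by Proposition~\ref{prop:H}. The quadratic form in the numerator is positive definite, and $\alpha^E>0$.
\end{proof}

\section{Conclusions and outlook}

The ground state energy of two distant atoms in non-relativistic QED obeys the Casimir-Polder law at fixed charge. The internal dynamics of the atoms, including their own photon clouds, enters the leading term only through two numbers per atom. The proof rests on a product map whose norm is allowed to grow like a power of the distance, as the creation operators of \cite{Du17} grow like a power of the time. We close with the limits of the result.

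\begin{enumerate}[(a)]
\item Theorem~\ref{thm:main} is conditional on (A1)--(A3). We have verified them for spinless hydrogen with $\Lambda\le\sqrt\alpha\,m$. At $\alpha=1/137$ this allows cutoffs up to about $44$\,keV, more than ten times the inverse Bohr radius. For heavier atoms, neutral dissociation is in general an assumption even without the radiation field.
\item Degenerate ground states are not covered. Such atoms can carry permanent moments, for which \eqref{eq:zero} fails and slower decay is expected.
\item The ultraviolet cutoff is fixed and the nuclei are static. The compactness argument in Lemma~\ref{lem:gap} gives no explicit constants, so we do not estimate the distance at which the $R^{-7}$ regime sets in.
\end{enumerate}

\appendix
\section{Notation and conventions}\label{app:not}

Scalar products are antilinear in the first argument. We write $a(f)=\int\bar f(k)\cdot a(k)\dd k$, $\Phi(f)=a(f)+a^*(f)$, $N=\dG(1)$ and $H_f=\dG(|k|)$. The vector index of $a(k)$ is suppressed. Spin matrices in a form factor are pulled out of $\Phi$. Braces denote anticommutators, and $O(R^{-\infty})$ means a bound $C_nR^{-n}$ for every $n$.

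For a bounded $q:\hh\to\hh\oplus\hh$, the operator $\Gamma(q)$ acts as $q^{\otimes n}$ on $n$ photons. The Fock space over $\hh\oplus\hh$ is identified with $\mathcal F\otimes\mathcal F$. On vectors with finitely many photons,
\begin{equation}\label{eq:gamma}
\Gamma(q)\,a^*(f)=a^*(qf)\,\Gamma(q),\qquad a(f)\,\Gamma(q)=\Gamma(q)\,a(q^*f).
\end{equation}
If $q$ is a contraction and $b\ge0$, then
\begin{equation}\label{eq:contr}
1-\Gamma(q)^*\Gamma(q)\le\dG(1-q^*q),\qquad\Gamma(q)^*\dG(b)\Gamma(q)\le\dG(q^*bq).
\end{equation}
Moreover $\|\dG(s^*s)^{1/2}\psi\|=\|s\,a(\cdot)\psi\|_{L^2}$, where $s$ acts on the variable $k$.

The pull-through formula holds for almost every $k$. As usual it is first tested against a core of $h$, and then becomes an identity between vectors because $h+|k|$ is self-adjoint and invertible. In the multipolar gauge it is the Coulomb gauge formula for $a(k)+i\lambda(k)$. The polynomial growth of $\lambda$ causes no difficulty, since we apply the formula only to vectors for which the required norms $\nn\cdot_p$ are finite. In \eqref{eq:multi} each step of the induction yields a vector in the domain of $H_f^{1/2}$, so the next annihilation operator is defined almost everywhere.

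\section{Validity of the assumptions for hydrogen}

\begin{Prop}\label{prop:H}
Let $Z_1=Z_2=1$, $g=0$ and $\Lambda\le\sqrt\alpha\,m$. Then (A1)--(A3) hold.
\end{Prop}
\begin{proof}
We work in the Coulomb gauge, and measure energies in units of $m\alpha^2$ and lengths in Bohr radii. In the original units $\sum_i\|G^i_x\|^2\le\alpha\Lambda^2/\pi$. The Schr\"odinger ground state times the photon vacuum therefore gives
\[
E_a\le-\frac12+\frac1{2\pi}<0,\qquad E_1+E_2\le-1+\frac1\pi<-\frac58 .
\]
By the diamagnetic inequality and $H_f\ge0$, the energy of any $\psi$ is at least the Schr\"odinger energy of the scalar function $x\mapsto\|\psi(x)\|_{\mathcal F}$, which has the same support. This proves (A2), since the Coulomb potential is at least $-1/\rho_0$ outside the ball of radius $\rho_0$. A ground state exists by Theorem~\ref{thm:GLL}. For a single spinless electron it is unique at every coupling \cite{Hi00,Hi02}, which is (A1).

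For (A3) we first bound the Schr\"odinger energy of two electrons and one proton, following \cite{Ba59}. Let $P$ project onto the product of two $1s$ states. Without the repulsion, the Hamiltonian is at least $-P-\frac58(1-P)$. In this product state the mean of $|x_1-x_2|^2$ is $6$, so the mean of $|x_1-x_2|$ is at most $\sqrt6$. The Cauchy-Schwarz inequality then gives $|x_1-x_2|^{-1}\ge P/\sqrt6\ge\frac38P$. Hence the energy is at least $-\frac58$.

Now apply an IMS partition which places each electron within $\rho_0/2$ of $X_1$, within $\rho_0/2$ of $X_2$, or farther than $\rho_0/4$ from both. For a function vanishing on $d\le\rho_0$, the terms with one electron near each nucleus are absent. In the remaining terms both electrons are near the same nucleus, or at least one is far from both. Their energies are at least $-\frac58$ and $-\frac12$, respectively, up to errors $O(\rho_0^{-1}+R^{-1})$. For large $\rho_0$ and $R$ this exceeds $E_1+E_2$ by a fixed amount.
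\end{proof}

\end{document}
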